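\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\IZ}{{\mathbb Z}}
\newcommand{\IQ}{{\mathbb Q}}
\newcommand{\IF}{{\mathbb F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\IE}{{\mathbb E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rank}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem*{corollaryint}{Corollary}
\numberwithin{equation}{section}

\title[Harmonic cocycles at finite times]{The Dimension of a Harmonic Cocycle at Finite Times and a Gap for Growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Erschler and Ozawa showed that a harmonic cocycle $b$ has a non-zero finite-dimensional summand exactly when $\|b(X_n)\|^2/n$ fails to concentrate along the random walk $X_n$. We prove a quantitative form of their theorem for finitely generated groups. We attach to time $n$ a number $d_n(b)$ which converges to the dimension of $b$, limits the speed of concentration, and is bounded linearly by entropy. On a group of slow growth, $b$ splits into finite-dimensional summands even if $d_n(b)$ is only known to be bounded by a small power of $\log n$. As an application, a finitely generated group is virtually nilpotent if its balls of large radius $r$ have at most $\exp((\log r)^{5/4})$ elements. The previous bound, due to Shalom and Tao, was $r^{c(\log\log r)^c}$.
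\end{abstract}
\maketitle

\section{Introduction}

\subsection*{Convention}
We fix a finitely generated group $G$ and a symmetric probability measure $\mu$ whose support $S$ is finite, generates $G$ and contains $e$. Put $p:=\min_{s\in S}\mu(s)$ and $B(r):=S^r$. We write $X_n=s_1\cdots s_n$ for the $\mu$-random walk and $H_n$ for the Shannon entropy of $X_n$. Hilbert spaces are real. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\subsection*{Formulation of the results}
Let $\pi$ be an orthogonal representation of $G$ on $\cH$. A \emph{cocycle} is a map $b\colon G\to\cH$ with $b(gx)=b(g)+\pi_gb(x)$. It is \emph{harmonic} if $\sum_s\mu(s)b(s)=0$, and \emph{normalized} if $\sum_s\mu(s)\|b(s)\|^2=1$. Its \emph{dimension} $\dim b$ is that of the closed span of $b(G)$. Its \emph{summands} are its projections to invariant subspaces. For a normalized harmonic cocycle put
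\[
\beta_n:=\frac12\IE\Bigl|\frac{\|b(X_n)\|^2}{n}-1\Bigr|^2 .
\]
Erschler and Ozawa \cite[Theorem A]{EO}, building on \cite{Oz}, proved that $\beta_n$ has a limit $\beta$, and that the following are equivalent: $\beta=0$; the variables $\|b(X_n)\|^2/n$ tend to a constant in probability; $b$ has no non-zero finite-dimensional summand. If $\beta>0$, they obtain a summand of dimension at most $1/\beta$.

That theorem concerns the limit $n\to\infty$. It gives no rate of concentration, and it produces a summand only from a bound on $1/\beta_n$ that is uniform in $n$. We address both points. Consider the covariance operator
\[
Q_n:=\frac1n\IE\bigl[b(X_n)\otimes b(X_n)\bigr],
\]
where $v\otimes v$ is the operator $\xi\mapsto\ip{\xi,v}v$. It is positive, of finite rank and of trace $1$, and its range contains $b(S)$. Taking the inverse on the range, we define the \emph{dimension of $b$ at time $n$} by
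\[
d_n(b):=\sum_{s\in S}\mu(s)\ip{Q_n^{-1}b(s),b(s)}=\Tr(Q_1Q_n^{-1}).
\]

\begin{maintheorem}\label{thm:A}
Let $b$ be a normalized harmonic cocycle on $G$.
\begin{enumerate}
\item One has $\lim_n d_n(b)=\dim b\in\{1,2,\dots,\infty\}$.
\item For every $n\ge2$,
\[
d_n(b)\le\frac{2n}{p}(H_n-H_{n-1})\quad\text{and}\quad
\beta_n\ge\frac2{n^2}\sum_{k=1}^{n-1}\frac{k}{d_k(b)}\ge\frac{p}{6H_n}.
\]
\item Let $1\le\gamma<2$ and $0\le\kappa<\frac1\gamma-\frac12$. Assume that
\[
\log|B(r)|=O\bigl((\log r)^\gamma\bigr)\quad\text{and}\quad
\min_{N\le n\le N^2}d_n(b)=O\bigl((\log N)^\kappa\bigr).
\]
Then $b$ is a direct sum of finite-dimensional cocycles.
\end{enumerate}
\end{maintheorem}

Parts (1) and (2) hold on every finitely generated group. They recover the exact dimension of $b$ from the walk, and show that the concentration in \cite{EO} is never faster than the entropy allows. The main assertion is (3). It yields exactly invariant finite-dimensional subspaces from approximately invariant ones whose dimensions may tend to infinity. Our setting is narrower than that of \cite{EO}, where locally compact groups and measures of unbounded support are allowed.

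A group has Shalom's property $H_{\mathrm{FD}}$ \cite{Sh} if each of its representations with non-zero first reduced cohomology has a non-zero finite-dimensional subrepresentation. By (2), the growth hypothesis in (3) implies the hypothesis on $d_n(b)$ with $\kappa=\gamma-1$. This value of $\kappa$ is admissible when $\gamma$ is less than
\[
\gamma_0:=\frac{1+\sqrt{17}}4=1.2807\ldots
\]

\begin{corollaryint}
Assume that $\log|B(r)|=O((\log r)^\gamma)$ for some $\gamma<\gamma_0$. Then every harmonic cocycle on $G$ is a direct sum of finite-dimensional cocycles, and $G$ has property $H_{\mathrm{FD}}$.
\end{corollaryint}

From this we obtain a strengthening of Gromov's theorem \cite{Gro}.

\begin{maintheorem}\label{thm:B}
Let $\gamma<\gamma_0$. If one of the three sequences
\[
\log|B(n)|,\qquad H_n,\qquad -\log\mu^{*2n}(e)
\]
is $O((\log n)^\gamma)$, then $G$ is virtually nilpotent.
\end{maintheorem}

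For example, every infinite finitely generated torsion group or simple group has $|B(r)|>\exp((\log r)^{1.28})$ for infinitely many $r$.

To our knowledge, the best earlier bound for arbitrary groups is that of Shalom and Tao \cite{ST}, who deduce virtual nilpotence from $|B(r)|\le r^{c(\log\log r)^c}$ with a small absolute constant $c>0$. Theorem~\ref{thm:B} raises the permitted degree $\log|B(r)|/\log r$ from a power of $\log\log r$ to a power of $\log r$. For entropy, Blachar \cite{Bl} recently proved a gap above $\log n$ with an unspecified superlogarithmic function. These two results need their hypothesis at one large scale only. We need ours at all large scales, so we do not recover their single-scale statements.

Grigorchuk's gap conjecture \cite{Gri} predicts that the threshold is of the form $\exp(r^\alpha)$, and we do not reach it. Such thresholds are known for special classes, including residually solvable groups \cite{Wi} and groups acting faithfully on rooted trees of bounded degree \cite{EMST}. Theorem~\ref{thm:B} requires no finite quotients.

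The proof uses several earlier ideas. The averaging of $b\otimes b$ is from \cite{Oz,EO}. Gradient estimates for harmonic functions in terms of entropy appear in \cite{EK,BDKY,Oz}; we use them in the form of the Cram\'er--Rao inequality. The shrinking of commutators near the identity goes back to the proofs of Jordan's theorem by Bieberbach and Frobenius. It was applied to approximate representations in \cite{ST}, and related counting arguments occur in \cite{BG}.

Two features account for the gain over \cite{ST}. First, our dimension bound is linear in the degree of growth, whereas Kleiner's method \cite{Kl} gives exponential bounds. Second, we make no induction on the degree at a finite scale. We compare all scales inside the single representation $\pi$, and show that the errors are summable, so that the orbits $\pi(G)b(s)$ are precompact.

\section{Harmonic cocycles, covariance and entropy}

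Put $h_n:=H_n-H_{n-1}$. This sequence is non-negative and non-increasing \cite{KV}, so $nh_n\le H_n\le\log|B(n)|$. A function $f$ on $G$ is harmonic if $f(g)=\sum_s\mu(s)f(gs)$ for all $g$.

\begin{lemma}\label{lem:entropy}
Let $n\ge1$. If $f$ is a harmonic function with values in a Hilbert space, then
\[
\sum_s\mu(s)\|f(s)-f(e)\|^2\le\frac{2h_n}{p}\IE\|f(X_n)\|^2 .
\]
If $f_1,f_2,\dots$ are real harmonic functions which are orthonormal in $L^2(\mu^{*n})$, then
\[
\sum_i\sum_s\mu(s)|f_i(s)-f_i(e)|^2\le\frac{2h_n}{p}.
\]
\end{lemma}

\begin{proof}
On the support of $\mu^{*n}$ put $\phi_s(x):=\mu^{*(n-1)}(s^{-1}x)/\mu^{*n}(x)$. Then $0\le\phi_s\le1/p$ and $\IE\phi_s(X_n)=1$. Moreover
\[
\sum_s\mu(s)\IE\bigl[(\phi_s\log\phi_s)(X_n)\bigr]=H_n-H_{n-1}.
\]
Since $y\log y-y+1\ge\frac p2(y-1)^2$ on $[0,1/p]$, we get
\[
\sum_s\mu(s)\|\phi_s-1\|^2_{L^2(\mu^{*n})}\le 2h_n/p .
\]
Harmonicity gives $f(s)-f(e)=\IE[f(X_n)(\phi_s(X_n)-1)]$. The first claim follows by the Cauchy--Schwarz inequality, and the second by Bessel's inequality.
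\end{proof}

Let $b$ be a normalized harmonic cocycle. We recall some facts from \cite[Section 2]{EO}. The map $T(Y):=\sum_s\mu(s)\pi_sY\pi_s^{-1}$ is a self-adjoint contraction on the Hilbert--Schmidt operators, and it preserves positivity. Since $b(X_n)$ is a martingale,
\begin{equation}\label{eq:Qn}
Q_n=\frac1n\sum_{k=0}^{n-1}T^kQ_1 .
\end{equation}
In particular $nQ_n\ge Q_1$, so the range of $Q_n$ does contain $b(S)$. By the mean ergodic theorem, $Q_n$ converges in $\|\cdot\|_2$ to a positive operator $Q_\infty$ commuting with $\pi(G)$. Write $Q_\infty=\sum_i\lambda_iE_i$ with distinct $\lambda_i>0$, and let $E_\infty$ be the projection onto its kernel. All these projections commute with $\pi(G)$, and the $E_i$ with $i\ne\infty$ have finite rank. By \eqref{eq:Qn},
\begin{equation}\label{eq:traces}
\Tr(E_iQ_1)=\lambda_i\rk E_i,\qquad \Tr(E_\infty Q_1)=\Tr(E_\infty Q_n)\quad\text{for all }n .
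\end{equation}

\begin{lemma}\label{lem:compact}
If the orbit $\pi(G)b(s)$ is precompact for every $s\in S$, then $E_\infty b=0$. Hence $b$ is the direct sum of the finite-dimensional cocycles $E_ib$.
\end{lemma}

\begin{proof}
The set $\{\pi_gQ_1\pi_g^{-1}:g\in G\}$ is precompact in the trace norm. So is its convex hull, which contains all $Q_n$. Thus $Q_n\to Q_\infty$ in the trace norm, and \eqref{eq:traces} gives $\Tr(E_\infty Q_1)=0$. This means that the cocycle $E_\infty b$ vanishes on $S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}, parts $(1)$ and $(2)$]
(1) We may assume that $b(G)$ spans a dense subspace of $\cH$. Then $E_\infty\ne0$ if and only if $\Tr(E_\infty Q_1)>0$. For $\lambda>0$, \eqref{eq:traces} gives
\[
d_n(b)\ge\Tr\bigl(Q_1(Q_n+\lambda)^{-1}\bigr)\xrightarrow[n\to\infty]{}
\frac{\Tr(E_\infty Q_1)}{\lambda}+\sum_i\frac{\lambda_i}{\lambda_i+\lambda}\rk E_i .
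\]
If $\dim\cH=\infty$, the right side tends to infinity as $\lambda\to0$. If $\dim\cH<\infty$, then $E_\infty=0$ by Lemma~\ref{lem:compact}. In this case $Q_\infty$ is invertible and $d_n(b)\to\Tr(Q_1Q_\infty^{-1})=\dim\cH$.

(2) Let $(\xi_i)$ be an orthonormal basis of the range of $Q_n$ with $Q_n\xi_i=\sigma_i\xi_i$. The harmonic functions $(n\sigma_i)^{-1/2}\ip{b(\cdot),\xi_i}$ are orthonormal in $L^2(\mu^{*n})$. Lemma~\ref{lem:entropy} therefore gives $d_n(b)/n\le2h_n/p$, for every $n\ge1$.

The martingale $\|b(X_k)\|^2-k$ has increments
\[
\bigl(\|b(s_{k+1})\|^2-1\bigr)-2\ip{b(X_k^{-1}),b(s_{k+1})}.
\]
The two terms are uncorrelated, because $X_k^{-1}$ has the law of $X_k$ and $\IE b(X_k)=0$. For $k\ge1$ the second term has variance $4k\Tr(Q_1Q_k)$. By the Cauchy--Schwarz inequality, $\Tr(Q_1Q_k)\,d_k(b)\ge(\Tr Q_1)^2=1$. Summing over $k$ gives the first lower bound for $\beta_n$. Finally, for $k\ge j:=\lfloor n/2\rfloor$ we have $h_k\le H_j/j\le3H_n/n$, so $k/d_k(b)\ge pn/(6H_n)$. There are at least $n/2$ such $k<n$, and the second bound follows.
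\end{proof}

The next lemma provides an approximate summand at each finite time.

\begin{lemma}\label{lem:projection}
For all integers $n,d\ge1$ there is an orthogonal projection $E$ of rank at most $d$ such that, for all $s\in S$,
\[
\|(1-E)b(s)\|^2\le\frac{2d_n(b)}{pd}\quad\text{and}\quad\|(1-E)\pi_sE\|\le d^2\sqrt{\frac2{pn}} .
\]
\end{lemma}

\begin{proof}
Counted with multiplicity, fewer than $d$ eigenvalues of $Q_n$ exceed $1/d$. So $(1/d,2/d)$ contains an open interval of length $d^{-2}$ disjoint from the spectrum. Let $E$ be the spectral projection for the eigenvalues above this interval. Then $\rk E\le d$ and
\[
\|(1-E)b(s)\|^2\le\frac2d\ip{Q_n^{-1}b(s),b(s)}\le\frac{2d_n(b)}{pd}.
\]
By \eqref{eq:Qn},
\[
\sum_s\mu(s)\|\pi_sQ_n-Q_n\pi_s\|_2^2=2\Tr\bigl((Q_n-TQ_n)Q_n\bigr)
=\frac2n\Tr\bigl((Q_1-T^nQ_1)Q_n\bigr)\le\frac2n .
\]
In an eigenbasis of $Q_n$, the entries of $\pi_sQ_n-Q_n\pi_s$ are those of $\pi_s$ multiplied by differences of eigenvalues. Hence $\|(1-E)\pi_sE\|_2\le d^2\|\pi_sQ_n-Q_n\pi_s\|_2$.
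\end{proof}

\section{Small rotations and finite-dimensional summands}

For an integer $\ell\ge2$ put
\begin{equation}\label{eq:parameters}
r:=\ell^{40},\qquad K:=\max\{r,|B(r^3)|\},\qquad \eta:=2^{-12}K^{-2/\log_2r},\qquad\ve:=K^{-12}.
\end{equation}
Thus $\log(1/\eta)$ is comparable to the degree of growth at scale $r^3$.

\begin{proposition}\label{prop:window}
There is $\ell_0$, depending only on $p$, such that the following holds for $\ell\ge\ell_0$. Let $b$ be a normalized harmonic cocycle, let $d\ge1$ be an integer, and let $E$ be an orthogonal projection of rank at most $d$. Assume that
\begin{equation}\label{eq:hyp}
(3\sqrt d/\eta)^{d^2}\le\ell\quad\text{and}\quad\|(1-E)\pi_sE\|\le\ve\ \text{ for all }s\in S.
\end{equation}
Then for every $g\in B(\ell^2)$ there is $g'\in B(\ell)$ such that, for all $s\in S$,
\[
\|\pi_gb(s)-\pi_{g'}b(s)\|\le2\|(1-E)b(s)\|+2/\ell .
\]
\end{proposition}

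Until the end of the proof of the proposition, we assume \eqref{eq:hyp}, we take $\ell$ large in terms of $p$, and implied constants depend only on $p$. The case $E=0$ is trivial, so let $V:=E\cH\ne0$. Put $L:=p^{-1/2}$, so that $\|b(s)\|\le L$. The first condition in \eqref{eq:hyp} implies
\[
d\le\ell,\qquad \eta\ge1/\ell,\qquad \log K\le20(\log\ell)(\log_2\ell)\le\ell .
\]

We first construct an action on $V$. Let $\IF$ be the free group on the set $S$, with word length $|\cdot|$. We evaluate $\pi$ and $b$ on $\IF$ through the natural map $\IF\to G$. Let $\rho_s\in O(V)$ be the orthogonal factor in the polar decomposition of $E\pi_s|_V$. The singular values of $E\pi_s|_V$ lie in $[\sqrt{1-\ve^2},1]$, so $\|\rho_sE-\pi_sE\|\le2\ve$. Extend $\rho$ to a representation of $\IF$, and let $\tau\colon\IF\to V$ be the $\rho$-cocycle with $\tau(s)=Eb(s)$. For $w\in\IF$ we have $\|\tau(w)\|\le L|w|$ and
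\begin{equation}\label{eq:approx}
\begin{gathered}
\|\rho_wE-\pi_wE\|\le2\ve|w|,\qquad \|\rho_wE-E\pi_w\|\le2\ve|w|,\\
\|\tau(w)-Eb(w)\|\le2L\ve|w|^2 .
\end{gathered}
\end{equation}
The first inequality follows by induction on $|w|$, and the second by taking adjoints. For the third, expand both cocycles along the word $w$. By the second inequality, their $i$-th terms differ by at most $2L\ve i$.

We measure the affine maps with translations scaled down by $r$. Put
\[
\hat w:=\begin{pmatrix}\rho_w&\tau(w)/r\\0&1\end{pmatrix},\qquad \nu(w):=\|\hat w-1\|_2 .
\]
The map $w\mapsto\hat w$ is a homomorphism. The matrix $\hat w-1$ has zero last row, and left multiplication by $\hat v$ acts on such matrices as $\operatorname{diag}(\rho_v,1)$ does. Hence $\nu(w^{-1})=\nu(w)$ and $\nu(vw)\le\nu(v)+\nu(w)$. From $\hat w^j-1=\sum_{i<j}\hat w^i(\hat w-1)$ and $\|\rho_w^i-1\|\le i\nu(w)$ we obtain
\begin{equation}\label{eq:powers}
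\nu(w^j)\ge j\nu(w)/2\qquad\text{if }j\ge1\text{ and }j\nu(w)\le1 .
\end{equation}
By \eqref{eq:approx},
\begin{equation}\label{eq:relators}
\nu(w)\le\ve r^6\le K^{-2}r^{-4}\qquad\text{if $|w|\le2r^3$ and $w$ is trivial in $G$.}
\end{equation}

Let $\cA$ be the set of short words with small rotation part:
\[
\cA:=\{a\in\IF:|a|\le2\ell,\ \|\rho_a-1\|_2\le\eta\}.
\]
We write $[a,x]=axa^{-1}x^{-1}$ and put $\theta:=\ell^2/r=\ell^{-38}$. Commutation with $a\in\cA$ always contracts small elements by a factor $O(\eta)$. The next lemma shows that the bound on growth forces a much stronger contraction.

\begin{lemma}\label{lem:commutator}
Let $a\in\cA$, and let $x\in\IF$ satisfy $|x|\le r$ and $\nu(x)\le1/20$. Then
\[
\nu([a,x])\le\theta\nu(x)+r^{-2}.
\]
\end{lemma}

\begin{proof}
Suppose not. Define $x_0:=x$ and $x_{k+1}:=[a,x_k]$, and put $Y_k:=\hat x_k-1$ and $\nu_k:=\nu(x_k)$. Then $\nu_1>\theta\nu_0$ and $\nu_1>r^{-2}$. We bound the ratios $q_k:=\nu_{k+1}/\nu_k$ on both sides, and then count products of powers of the $x_k$.

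Put $o:=\operatorname{diag}(\rho_a,1)$ and $\omega:=\|\tau(a)\|/r\le2L\ell/r$. The operator $A(Y):=oYo^{-1}-Y$ on matrices has norm at most $2\eta$. It satisfies $\|A^*Y\|_2=\|AY\|_2$, since conjugation by $o$ is orthogonal. We have
\[
\hat aY_k\hat a^{-1}-Y_k=Y_{k+1}+Y_{k+1}Y_k,\qquad \hat aY_k=oY_k,\qquad \|\hat a^{-1}-o^{-1}\|=\omega .
\]
Therefore
\begin{equation}\label{eq:linear}
\|AY_k-Y_{k+1}\|_2\le\nu_k(\omega+\nu_{k+1}).
\end{equation}
As $\omega\le\eta$, this gives $(1-\nu_k)\nu_{k+1}\le3\eta\nu_k$. By induction, $\nu_{k+1}\le4\eta\nu_k\le2^{-10}\nu_k$ for all $k$. In particular $\sum_k\nu_k\le1/16$.

For the lower bound, apply \eqref{eq:linear} at $k$ and at $k+1$:
\begin{align*}
\nu_{k+1}^2&=\ip{A^*Y_{k+1},Y_k}+\ip{Y_{k+1},Y_{k+1}-AY_k}\\
&\le\nu_k\bigl(\nu_{k+2}+\nu_{k+1}(\omega+\nu_{k+2})\bigr)+\nu_k\nu_{k+1}(\omega+\nu_{k+1}).
\end{align*}
If $\nu_{k+1}>0$, divide by $\nu_k\nu_{k+1}$ and use $\nu_{k+2}\le\nu_{k+1}=q_k\nu_k$ to get
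\[
q_{k+1}\ge(1-2\nu_k)q_k-2\omega .
\]
Put $t_0:=\lceil\log_2r\rceil$. Since $t_0\omega=O(\theta\ell^{-1}\log\ell)$, induction shows that for $k\le t_0$
\[
q_k\ge q_0\prod_{i<k}(1-2\nu_i)-2k\omega\ge\tfrac78\theta-2t_0\omega\ge\theta/2 .
\]

Let $t$ be the first index with $\nu_t<K^{-2}\nu_0$. The choice of $\eta$ gives $(4\eta)^{t_0}<K^{-2}$, so $t\le t_0$. By minimality of $t$ and $\nu_0\ge\nu_1>r^{-2}$,
\begin{equation}\label{eq:last}
\nu_t\ge(\theta/2)K^{-2}\nu_0\ge K^{-2}r^{-3}.
\end{equation}
For $1\le k\le t$ put $M_k:=\lfloor1/(16q_{k-1})\rfloor$, and consider the words
\[
x_1^{j_1}x_2^{j_2}\cdots x_t^{j_t},\qquad0\le j_k<M_k .
\]
Since $q_{k-1}\le2^{-10}$, we have $M_k\ge q_{k-1}^{-1/2}$. So the number of tuples $(j_k)$ is at least $(\nu_0/\nu_t)^{1/2}>K$. Also $M_k\le1/(8\theta)$ and
\[
|x_k|\le2^k(|x|+2|a|)\le2^{k+1}r .
\]
As $2^t\le2r$, each word has length at most $2^{t+2}r/(8\theta)\le r^3$. Hence two different tuples give words $w,w'$ with the same image in $G$.

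Let $k$ be the first index at which these tuples differ. Then $w^{-1}w'=v^{-1}x_k^jv'$, where $0<|j|<M_k$ and
\[
\nu(v),\,\nu(v')\le\sum_{k<i\le t}M_i\nu_i\le\frac1{16}\sum_{i\ge k}\nu_i\le\frac{\nu_k}8 .
\]
Since $|j|\nu_k\le\nu_{k-1}\le1$, \eqref{eq:powers} gives $\nu(x_k^j)\ge\nu_k/2$. With \eqref{eq:last} we obtain
\[
\nu(w^{-1}w')\ge\nu_k/4\ge K^{-2}r^{-3}/4 .
\]
This contradicts \eqref{eq:relators}.
\end{proof}

We next choose approximate coset representatives. Start with $U=\{1\}\subset\IF$. As long as there are $u\in U$ and $s\in S$ with $\|\rho_{us}-\rho_{u'}\|_2>\eta$ for all $u'\in U$, add $us$ to $U$. By comparison of volumes, an $\eta$-separated subset of $O(V)$ has at most $(1+2\sqrt d/\eta)^{d^2}\le\ell$ elements. So the process stops, and every word in $U$ has length less than $\ell$. For all $u\in U$ and $s\in S$ there is now $u'\in U$ with $usu'^{-1}\in\cA$. By induction on $k$, every $g\in B(k)$ is the image of an element
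\begin{equation}\label{eq:normalform}
w=a_1\cdots a_ku\in\IF,\qquad |w|\le k,\quad a_i\in\cA,\quad u\in U .
\end{equation}

\begin{lemma}\label{lem:fixed}
For all $a\in\cA$, $u\in U$ and $s\in S$, one has $\|(\rho_a-1)\rho_uEb(s)\|\le\ell^{-3}$.
\end{lemma}

\begin{proof}
Put $m:=\ell^{16}$. We first show that the harmonic function
\[
f(g):=(\rho_a-1)^2Eb(g)
\]
has norm $O(\ell)$ on $B(2m)$. For every $x\in\IF$, the cocycle identity gives
\begin{equation}\label{eq:translation}
\tau([a,x])=(\rho_a-1)\tau(x)+(1-\rho_{[a,x]})\tau(x)+(1-\rho_{axa^{-1}})\tau(a),
\end{equation}
and the last term has norm at most $4L\ell$.

Let $x=a_1\cdots a_{2m}$ with $a_i\in\cA$. Put $y:=[a,x]$ and $z:=[a,y]$. Then $|x|$, $|y|$, $\|\tau(x)\|$ and $\|\tau(y)\|$ are all $O(\ell m)$. Since $\nu(a_i)\le\eta+2L\ell/r\le1/20$, Lemma~\ref{lem:commutator} gives $\nu([a,a_i])\le\theta$. Hence
\[
\|\rho_y-1\|_2=\|\rho_a\rho_x-\rho_x\rho_a\|_2\le\sum_i\|\rho_a\rho_{a_i}-\rho_{a_i}\rho_a\|_2\le2m\theta .
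\]
As $m^2\theta\le1$, \eqref{eq:translation} yields
\begin{equation}\label{eq:first}
\|\tau(y)-(\rho_a-1)\tau(x)\|=O(\ell).
\end{equation}
Moreover $\nu(y)\le2m\theta+\|\tau(y)\|/r=O(m\theta)$. So Lemma~\ref{lem:commutator} applies to $y$, and gives $\nu(z)=O(m\theta^2)=O(\ell^{-60})$. Consequently $\|\tau(z)\|\le r\nu(z)\le1$ and $\|(1-\rho_z)\tau(y)\|\le1$. Now \eqref{eq:translation}, with $y$ in place of $x$, gives $\|(\rho_a-1)\tau(y)\|=O(\ell)$. Together with \eqref{eq:first}, this shows that
\[
\|(\rho_a-1)^2\tau(x)\|=O(\ell).
\]
By \eqref{eq:normalform}, any $g\in B(2m)$ is the image of some $w=xu'$ with $x$ as above, $u'\in U$ and $|w|\le2m$. We have $\|\tau(w)-\tau(x)\|\le L\ell$, and $\|\tau(w)-Eb(g)\|\le1$ by \eqref{eq:approx}. So $\|f(g)\|=O(\ell)$, as claimed.

Apply the first part of Lemma~\ref{lem:entropy} at time $m$ to the function $g\mapsto f(ug)$. Since $h_m\le(\log K)/m\le\ell/m$, we get
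\[
\|(\rho_a-1)^2E\pi_ub(s)\|^2=\|f(us)-f(u)\|^2=O(\ell^3/m)=O(\ell^{-13}).
\]
By \eqref{eq:approx}, the vector $v:=\rho_uEb(s)$ therefore satisfies $\|(\rho_a-1)^2v\|=O(\ell^{-13/2})$. Finally, since $\rho_a$ is orthogonal,
\[
\|(\rho_a-1)v\|^2=\ip{(\rho_a^{-1}-1)(\rho_a-1)v,v}\le\|(\rho_a-1)^2v\|\,\|v\|\le\ell^{-6}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Represent $g$ by $w=a_1\cdots a_ku$ as in \eqref{eq:normalform}, with $k=\ell^2$. Let $g'\in B(\ell)$ be the image of $u$. By telescoping and Lemma~\ref{lem:fixed},
\[
\|\rho_wEb(s)-\rho_uEb(s)\|\le\sum_{i=1}^k\|(\rho_{a_i}-1)\rho_uEb(s)\|\le1/\ell .
\]
By \eqref{eq:approx}, $\|\pi_gEb(s)-\pi_{g'}Eb(s)\|\le1/\ell+4L\ve\ell^2\le2/\ell$. The component $(1-E)b(s)$ contributes at most twice its norm.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}, part $(3)$]
The condition on $\kappa$ allows us to choose $\delta>0$ with
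\begin{equation}\label{eq:exponents}
2(\gamma\kappa+2\delta)+\gamma-1<1 .
\end{equation}
Implied constants may now depend on $G$, $\mu$, $b$ and the exponents, but not on $\ell$. For large $\ell$, the parameters \eqref{eq:parameters} satisfy
\[
\log K=O\bigl((\log\ell)^\gamma\bigr),\qquad\log(1/\eta)=O\bigl((\log\ell)^{\gamma-1}\bigr).
\]
The hypothesis with $N=K^{25}$ provides $n\ge K^{25}$ with $d_n(b)=O((\log\ell)^{\gamma\kappa})$. Apply Lemma~\ref{lem:projection} with this $n$ and with $d:=\lceil(\log\ell)^{\gamma\kappa+2\delta}\rceil$. Since $K\ge\ell^{40}$, the resulting projection satisfies, for large $\ell$,
\[
\|(1-E)\pi_sE\|\le K^{-12},\qquad\|(1-E)b(s)\|=O\bigl((\log\ell)^{-\delta}\bigr).
\]
By \eqref{eq:exponents}, $d^2\log(3\sqrt d/\eta)=o(\log\ell)$. Thus \eqref{eq:hyp} holds.

By Proposition~\ref{prop:window}, there is $C$ such that, for all large $\ell$, every point of $\pi(B(\ell^2))b(s)$ lies within $C(\log\ell)^{-\delta}$ of $\pi(B(\ell))b(s)$. We use this for $\ell,\ell^2,\ell^4,\dots$. It follows that every point of $\pi(G)b(s)$ lies within
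\[
C(\log\ell)^{-\delta}\sum_{j\ge0}2^{-j\delta}
\]
of the finite set $\pi(B(\ell))b(s)$. This distance tends to $0$ as $\ell\to\infty$. So $\pi(G)b(s)$ is precompact, and Lemma~\ref{lem:compact} completes the proof.
\end{proof}

\section{Application to the growth of groups}

\begin{proof}[Proof of the Corollary]
We may assume that $\gamma\ge1$. Let $b$ be a normalized harmonic cocycle. By Theorem~\ref{thm:A}(2), for $N\ge2$,
\[
(\log N)\min_{N\le n\le N^2}d_n(b)\le\sum_{n=N}^{N^2}\frac{d_n(b)}n\le\frac2pH_{N^2}=O\bigl((\log N)^\gamma\bigr).
\]
The inequality $\gamma-1<\frac1\gamma-\frac12$ is equivalent to $2\gamma^2-\gamma-2<0$, that is, to $\gamma<\gamma_0$. So Theorem~\ref{thm:A}(3) applies with $\kappa=\gamma-1$. Property $H_{\mathrm{FD}}$ follows, because every reduced cohomology class has a harmonic representative (see \cite[Section 2]{EO}).
\end{proof}

We will use the following known results.
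\begin{itemize}
\item An infinite finitely generated amenable group with property $H_{\mathrm{FD}}$ has a finite-index subgroup that surjects onto $\IZ$ (Shalom \cite[Theorem 4.3.1]{Sh}).
\item If a finitely generated group has subexponential growth, then every normal subgroup with solvable quotient is finitely generated (Rosset \cite{Ros}). By passing to a finite-index subgroup, the same holds for virtually solvable quotients.
\item A virtually polycyclic group of subexponential growth is virtually nilpotent (Wolf \cite{Wo}).
\item If a term of the upper central series has finite index in a group, then a term of the lower central series is finite (Baer, see \cite[14.5.1]{Rob}).
\end{itemize}

The usual induction on the degree of growth is not available to us, and the next lemma replaces it. Explicit estimates of this kind are studied in \cite{LMTT}.

\begin{lemma}\label{lem:hirsch}
If $\log|B(r)|=O((\log r)^\gamma)$ with $1\le\gamma<3/2$, then the Hirsch lengths of the virtually nilpotent quotients of $G$ are bounded.
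\end{lemma}

\begin{proof}
Let $\Gamma$ be an infinite virtually nilpotent quotient, with the word length given by $S$. Choose a torsion-free nilpotent normal subgroup $\Lambda$ of finite index. The abelianization of $\Lambda$ modulo torsion is $\IZ^k$ for some $k\ge1$. Let $\Gamma_1$ be the kernel of the conjugation action of $\Gamma$ on it. A finite subgroup of $GL_k(\IZ)$ embeds in $GL_k(\IZ/3\IZ)$, so $[\Gamma:\Gamma_1]\le3^{k^2}$. By Schreier's lemma, $\Gamma_1$ has a set of generators of length at most $R:=2\cdot3^{k^2}$.

After tensoring with $\IQ$, the lower central factors of $\Lambda$ are quotients of tensor powers of $\IQ^k$, so $\Gamma_1$ acts trivially on them. Hence $\Gamma_1$ acts trivially on the factors of the isolated lower central series of $\Lambda$. Thus $\Lambda$ lies in a term of the upper central series of $\Gamma_1$. By Baer's theorem, $\Gamma_1$ has a finite normal subgroup with torsion-free nilpotent quotient $\Delta$. The group $\Lambda$ embeds in $\Delta$ with finite index. So $\Delta$ has the same Hirsch length as $\Gamma$, and its abelianization has rank $k$.

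Choose $k$ of the generators which are independent in the abelianization of $\Delta$. Their ordered products with exponents in $[0,R)$ are distinct, so $|B(kR^2)|\ge R^k$. This gives $k^3=O(k^{2\gamma})$. Hence $k$ and $R$ are bounded independently of $\Gamma$.

Let $c$ be the nilpotency class of $\Delta$. Since $\Delta$ is torsion-free, each of its first $c$ lower central factors is infinite. For $i\le c$ we can therefore choose a commutator $z_i$ of weight $i$ in the generators, of length at most $4^iR$, which has infinite order in the $i$-th factor. The products $z_1^{j_1}\cdots z_c^{j_c}$ with $0\le j_i<2^c$ are distinct, so $|B(c8^cR)|\ge2^{c^2}$. This gives $c^2=O(c^\gamma)$, and $c$ is bounded as well. The Hirsch length of $\Delta$ is at most $k+k^2+\dots+k^c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We may assume that $\gamma\ge1$. Suppose first that $\log|B(r)|=O((\log r)^\gamma)$. This condition passes to quotients and to finitely generated subgroups. It implies subexponential growth, and hence amenability.

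By Lemma~\ref{lem:hirsch}, there is a virtually nilpotent quotient $G/N$ of maximal Hirsch length. By Rosset's theorem, $N$ is finitely generated, so it has property $H_{\mathrm{FD}}$ by the Corollary. Suppose that $N$ is infinite. By Shalom's theorem it has a finite-index subgroup $N_1$ with infinite abelianization. Shrinking $N_1$, we may assume that it is characteristic in $N$. Then $G/[N_1,N_1]$ is virtually polycyclic, hence virtually nilpotent by Wolf's theorem. Its Hirsch length exceeds that of $G/N$, a contradiction. So $N$ is finite. Thus $G$ is virtually polycyclic, and therefore virtually nilpotent.

It remains to deduce the bound on growth from either of the other hypotheses. Put $P_n:=\mu^{*2n}(e)=\sum_x\mu^{*n}(x)^2$. Jensen's inequality gives $-\log P_n\le H_n$, so we may assume that $-\log P_n=O((\log n)^\gamma)$. We use the argument of Coulhon and Saloff-Coste \cite{CS}. Let $f=\mu^{*n}\in\ell_2(G)$ and $f_g(x):=f(xg)$. Then
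\[
\sum_g\mu^{*2}(g)\|f_g-f\|^2=2(P_n-P_{n+1}),
\]
and $\mu^{*2}(s)\ge p^2$ for $s\in S$. By the triangle inequality,
\[
\|f_g-f\|^2\le2r^2p^{-2}(P_n-P_{n+1})\qquad\text{for }g\in B(r).
\]
On the other hand $\sum_g\ip{f_g,f}=1$, so the average of $\|f_g-f\|^2$ over $B(r)$ is at least $2(P_n-|B(r)|^{-1})$. It follows that
\[
P_{n+1}-|B(r)|^{-1}\le(1-p^2r^{-2})\bigl(P_n-|B(r)|^{-1}\bigr).
\]
Iterating up to $n=r^4$ and using $|B(r)|\le|S|^r$, we obtain for large $r$
\[
P_{r^4}\le|B(r)|^{-1}+e^{-p^2r^2}\le2|B(r)|^{-1}.
\]
Hence $\log|B(r)|=O((\log r)^\gamma)$, and the first part of the proof applies.
\end{proof}

\end{document}
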